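\documentclass[a4paper,12pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[round]{natbib}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\tn}[1]{[\![#1]\!]}

\title{A Monotonicity Approach to Interface Fluctuations\\ without Detailed Balance}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study $\R^n$-valued interfaces on $\Z^d$, $d\geq2$, driven by white noise and by the divergence of a strongly monotone and Lipschitz $C^1$ flux. The flux need not derive from a potential, so neither a Gibbs measure nor a comparison principle is available. We show that each slope carries a unique steady state, whose fluctuations converge to the Edwards--Wilkinson equation obtained by linearizing the effective flux. For a scalar interface, the static limit is a Gaussian free field. We also compute the term of order $|x|^{-d}$ in the covariance of two local observables, and we prove a central limit theorem for height differences at scale $\sqrt{\log|x|}$ when $d=2$. No smallness assumption is made. The proofs rest on averaged heat kernel bounds and a local limit theorem for parabolic systems whose coefficients are only stationary and ergodic.
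\end{abstract}

\section{Introduction}

Random interfaces are among the simplest systems in which local interactions create correlations of infinite range. In thermal equilibrium, and for convex energies, their large scale behavior is that of the Gaussian free field. However, many interfaces and elastic media are not in equilibrium. The forces may fail to derive from an energy, as in the odd elastic solids of \citet{odd}, or different components may be held at different temperatures. As long as the drift is a divergence, one expects the fluctuations to follow the linear equation of \citet{EW}, with renormalized coefficients. The obstacle to a proof is that the steady state of such a system is unknown.

In this paper we prove this prediction for lattice interfaces whose flux is strongly monotone. The heights may have several components, and the flux may be arbitrarily far from a linear map and from a gradient.

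We first show that there is exactly one steady state for each slope, and that the mean flux is a continuously differentiable function of the slope (theorem \ref{thm:steady}). The derivative of the mean flux defines a linear equation, which we drive with the same noise as the nonlinear one. We then compare the two interfaces in three ways. Their rescaled fluctuation fields have the same limit, which is the Edwards--Wilkinson equation (theorem \ref{thm:EW}). Their correlations agree pointwise at leading order (theorem \ref{thm:cov}). In two dimensions, their height differences have the same logarithmic variance and the same Gaussian limit (theorem \ref{thm:2d}). The last result is a Mermin--Wagner theorem which does not use detailed balance.

Monotonicity plays the role usually given to the Gibbs measure. It makes two interfaces driven by the same noise approach each other, and so the linearized dynamics is a contraction. The fluctuations can be expressed through the heat kernel of this dynamics. This kernel solves a system with random coefficients, it may change sign, and the De Giorgi--Nash--Moser theory does not apply to it. We show that, on average, the contraction property and translation invariance are enough to recover the optimal decay. Ergodicity then gives a local limit theorem (theorem \ref{thm:llt}).

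Three assumptions are kept throughout. The flux is continuously differentiable with a bounded derivative, this derivative is uniformly positive, and the noise is additive. Our limit theorems come without a rate.

There is a large literature on the reversible model. \citet{FS} proved uniqueness of the ergodic gradient Gibbs measures and the hydrodynamic limit. The Gaussian limit is due to \citet{NS} and, for the dynamics, to \citet{GOS}. Its coefficient was identified with the Hessian of the surface tension by \citet{AW} and \citet{AD}. \citet{DD} bounded the gradient covariances by $C|x|^{-d}$, and \citet{Hilger} computed their leading term for small perturbations of Gaussian models. Height differences in two dimensions are studied by \citet{CS} and \citet{Wu}. Non-convex potentials are treated by \citet{ABKM} and \citet{BCS}, among others. All these works concern Gibbs measures.

The work closest to ours is that of \citet{CDS}. They consider a scalar continuum version of the model with a strongly monotone flux, and prove its hydrodynamic limit by a purely dynamical argument. Their result is a law of large numbers. To our knowledge, the fluctuations of a general monotone interface have remained open, on the lattice as well as in the continuum. We settle the stationary lattice problem.

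On the side of heat kernels, averaged gradient estimates for scalar equations with stationary coefficients were obtained by \citet{CN}, \citet{DD} and \citet{DKS}. The last paper also proves local limit theorems. \citet{CGO} showed that stationarity can replace the maximum principle for elliptic systems. For parabolic systems, \citet{BCF} prove a Liouville theorem under ergodicity, and \citet{PWX} obtain quantitative expansions of the kernel under a spectral gap inequality and local regularity assumptions. Our expansion is qualitative, but it needs no mixing condition. This matters here, since the coefficients are functions of the unknown steady state. Other tools are credited where they are used.

Section \ref{sec:model} introduces the model. Section \ref{sec:analysis} constructs the steady state and studies the linearized dynamics. Section \ref{sec:fluct} proves the three limit theorems. Section \ref{sec:comment} compares them with the reversible case, and section \ref{sec:concl} contains closing remarks.

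\section{The model}\label{sec:model}

Let $d\geq2$, $n\geq1$ and $M=\R^{n\times d}$. An interface is a map $\phi:\Z^d\to\R^n$. Its gradient $\nabla\phi(x)\in M$ has columns $\phi(x+e_j)-\phi(x)$. We denote by $\nabla^*$ the adjoint of $\nabla$ and set $\Delta=-\nabla^*\nabla$. The interface evolves according to
\begin{equation}\label{eq:phi}
d\phi_t=-\nabla^*a(\nabla\phi_t)\,dt+\sigma\,dB_t .
\end{equation}
Here the $B(x)$, $x\in\Z^d$, are independent Brownian motions in $\R^n$, and $\sigma$ is any $n\times n$ matrix. We write $\Sigma=\sigma\sigma^T$. The flux $a:M\to M$ is of class $C^1$, and there are $0<\lambda\leq\Lambda$ such that every matrix $A=Da(p)$ satisfies
\begin{equation}\label{eq:ell}
\langle A\zeta,\zeta\rangle\geq\lambda|\zeta|^2,\qquad |A\zeta|\leq\Lambda|\zeta|,\qquad\zeta\in M.
\end{equation}
No symmetry is required of $A$.

The model of \citet{FS} corresponds to $n=1$, $\Sigma=2$ and $a(p)_j=V'(p_j)$. A simple example outside this class is $n=1$, $d=2$ and $a(p)=(p_1+\gamma\sin p_2,\,p_2)$ with $0<|\gamma|<2$. The Jacobian of the drift is then not symmetric, and its off-diagonal entries take both signs. Another example is $a(p)=DW(p)+Kp$, where $W$ is uniformly convex with a bounded continuous Hessian and $K$ is any antisymmetric map on $M$.

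The gradient $\eta_t=\nabla\phi_t$ solves the closed equation
\begin{equation}\label{eq:eta}
d\eta_t=-\nabla\nabla^*a(\eta_t)\,dt+\nabla\sigma\,dB_t .
\end{equation}
The drift is Lipschitz on the space where $\sum_xe^{-|x|}|\eta(x)|^2<\infty$, so \eqref{eq:eta} is well posed path by path in this space. A \emph{steady state of slope} $\xi\in M$ is a law on gradient fields which is invariant under \eqref{eq:eta}, invariant and ergodic under lattice translations, and such that $\eta(0)$ has mean $\xi$ and a finite second moment. A \emph{local observable} is a real $C^1$ function $F$, with bounded derivative, of finitely many variables $\eta(z)$. We write $\partial F(z)\in M$ for its derivative with respect to $\eta(z)$.

We work on the canonical space $\Omega$ of two-sided Brownian increments, and $\cF_t$ is generated by the increments before time $t$. The space-time shifts $\tau_{t,x}$ preserve the measure, and the spatial shifts are already ergodic. A random variable $f$ is identified with the stationary field $f_t(x)=f\circ\tau_{t,x}$.

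Let us fix some notation. We write $\|\cdot\|$ for the norm of $\ell^2(\Z^d)$, $\|\cdot\|_2$ for that of $L^2(\Omega)$, and $|\cdot|$ for Euclidean and Hilbert--Schmidt norms. Frequencies belong to $\mathbb T^d=[-\pi,\pi)^d$, which carries its normalized Lebesgue measure. The symbol of $\nabla$ is $b\mapsto b\otimes q(k)$ and that of $\nabla^*$ is $\zeta\mapsto\zeta\,\overline{q(k)}$, where
\[
q(k)=(e^{ik_j}-1)_{j\leq d},\qquad \tfrac2\pi|k|\leq|q(k)|\leq|k| .
\]
Constants $C$ may depend on $d,n,\lambda,\Lambda,\sigma$ and on the observables or test functions at hand.

\section{Analysis of the steady state and the linearized dynamics}\label{sec:analysis}

\subsection{Characterization of the steady state}

We construct the steady state by the contraction argument of \citet{Zar}. Set $\kappa=\Lambda^2/\lambda$ and $\rho=(1-\lambda^2/\Lambda^2)^{1/2}<1$. Expanding the square shows that \eqref{eq:ell} implies
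\begin{equation}\label{eq:contr}
|(\kappa-A)\zeta|\leq\rho\kappa|\zeta| .
\end{equation}
Let $\Pi$ be the spectral measure of the shifts, so that $f\circ\tau_{t,x}=\int e^{i(\omega t+p\cdot x)}d\Pi(\omega,p)f$. By ergodicity, $\Pi(\{(0,0)\})$ is the expectation. For $\operatorname{Re}z\geq0$ we define
\[
r(z,p)\zeta=\frac{(\zeta\,\overline{q(p)})\otimes q(p)}{z+\kappa|q(p)|^2}\quad(p\neq0),\qquad r(z,0)=0,\qquad \cR=\int r(i\omega,p)\,d\Pi(\omega,p).
\]
The matrix $r(z,p)$ is an orthogonal projection multiplied by $|q|^2/(z+\kappa|q|^2)$. Hence, for $f\in L^2(\Omega;M)$,
\begin{equation}\label{eq:R}
\|\cR f\|_2\leq\kappa^{-1}\|f\|_2,\qquad \E\,\cR f=0,\qquad \E\langle\cR f,f\rangle=\kappa\|\cR f\|_2^2 .
\end{equation}
By dominated convergence in the spectral variable, $\cR f$ is the limit in $L^2$, as $T\to\infty$, of $\int_0^T(\nabla e^{\kappa u\Delta}\nabla^*f_{-u})(0)\,du$. Thus $\cR f$ defines a real gradient field, it is $\cF_0$-measurable if $f$ is, and
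\begin{equation}\label{eq:Req}
\partial_t\cR f=\kappa\Delta\cR f+\nabla\nabla^*f .
\end{equation}

Given a random matrix $A$ which satisfies \eqref{eq:ell}, the bounds \eqref{eq:contr} and \eqref{eq:R} show that there is a unique square integrable random linear map $m:M\to M$ such that
\begin{equation}\label{eq:m}
m\zeta=\zeta+\cR(\kappa-A)m\zeta,\qquad\zeta\in M .
\end{equation}
We set $\bar A=\E[Am]$. Apply the last identity of \eqref{eq:R} to $f=(\kappa-A)m\zeta$. Since $\cR f=m\zeta-\zeta$ has mean zero, we find $\E\langle m\zeta-\zeta,Am\zeta\rangle=0$. Therefore $\langle\bar A\zeta,\zeta\rangle\geq\lambda\|m\zeta\|_2^2\geq\lambda|\zeta|^2$. As $|\bar A\zeta|\leq\Lambda\|m\zeta\|_2$, we also get $\|m\zeta\|_2\leq(\Lambda/\lambda)|\zeta|$. So $\bar A$ satisfies \eqref{eq:ell}, with $\Lambda^2/\lambda$ in place of $\Lambda$.

\begin{theorem}\label{thm:steady}
For every $\xi\in M$ there is a unique steady state $\mu_\xi$ of slope $\xi$. It is the law of a solution $\eta$ of \eqref{eq:eta} which is a stationary field on $\Omega$, adapted to $(\cF_t)$. For every local observable $F$, the function $\bar F(\xi)=\int F\,d\mu_\xi$ is of class $C^1$, and
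\begin{equation}\label{eq:DF}
D\bar F(\xi)=\sum_z\E\big[m_0(z)^T\,\partial F(z)\big],
\end{equation}
where $m$ is associated with $A=Da(\eta_0(0))$ and $\partial F$ is evaluated at $\eta_0$. In particular, the effective flux $\bar a(\xi)=\int a(\eta(0))\,d\mu_\xi$ satisfies $D\bar a(\xi)=\bar A$.
\end{theorem}

\begin{proof}
We start with existence. As in \citet{CDS}, we remove the noise with a linear equation. Let $Z=\int_{-\infty}^0(\nabla e^{\kappa|t|\Delta}\sigma\,dB_t)(0)$. This Gaussian variable has $\E|Z|^2=|\sigma|^2/(2\kappa)$, and its field is a gradient which solves $dZ=\kappa\Delta Z\,dt+\nabla\sigma\,dB$. By \eqref{eq:contr} and \eqref{eq:R}, the equation
\begin{equation}\label{eq:fix}
\eta=\xi+Z+\cR\big(\kappa\eta-a(\eta)\big)
\end{equation}
has a unique solution $\eta^\xi$ in $L^2(\Omega,\cF_0;M)$, and $\xi\mapsto\eta^\xi$ is Lipschitz. The corresponding field is a gradient, so $\Delta\eta=-\nabla\nabla^*\eta$. Together with \eqref{eq:Req}, this gives \eqref{eq:eta}. The field is adapted, has mean $\xi$, and is a factor of an ergodic system. Hence its law is a steady state.

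We turn to the dependence on $\xi$. The quotient $w=(\eta^{\xi+\epsilon\zeta}-\eta^\xi)/\epsilon$ solves $w=\zeta+\cR(\kappa-A')w$, where $A'$ is the average of $Da$ on the segment between $\eta^\xi$ and $\eta^{\xi+\epsilon\zeta}$. Subtracting \eqref{eq:m}, we obtain
\[
\kappa(1-\rho)\|w-m\zeta\|_2\leq\|(A-A')m\zeta\|_2 .
\]
The right-hand side tends to $0$ with $\epsilon$, because $A'$ is bounded and converges to $A$ in probability. The same inequality shows that $m$ is continuous in $\xi$. So $\xi\mapsto\eta^\xi$ is $C^1$ with values in $L^2$, with derivative $m$. The chain rule gives \eqref{eq:DF}.

For uniqueness we use the coupling of \citet{FS}. Let $\eta'_0$ be independent of the noise, with law another steady state of slope $\xi$, and let $\eta'_t$ solve \eqref{eq:eta} with the same noise as $\eta_t$. Set $w=\eta'-\eta$ and $j=a(\eta')-a(\eta)$. For $\epsilon>0$, define
\[
\chi=(\epsilon-\Delta)^{-1}\nabla^*w_0,\qquad u_t=\chi-\int_0^t\nabla^*j_s\,ds .
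\]
Since $w_0$ is a gradient, $w_t-\nabla u_t$ is equal at all times to $y=\epsilon(\epsilon-\Delta)^{-1}w_0$. Both $\eta_0$ and $\eta_0'$ are ergodic with mean $\xi$, so $\|y(0)\|_2\to0$ as $\epsilon\to0$. All these fields are stationary in space. Evaluating them at the origin and summing by parts, we get
\[
\frac{d}{dt}\E|u_t|^2=-2\E\langle w_t-y,j_t\rangle\leq-\lambda\E|w_t|^2+\frac{\Lambda^2}{\lambda}\E|y|^2 .
\]
We integrate over $[0,T]$, divide by $T$, and let $T\to\infty$ and then $\epsilon\to0$. This shows that $\E|w_t(0)|^2\to0$ along a sequence of times. The laws of $\eta_t$ and $\eta'_t$ do not depend on $t$, so they are equal.
\end{proof}

\subsection{Decay of the linearized dynamics}

We now consider the system
\begin{equation}\label{eq:lin}
\partial_tw=-\nabla^*A_t\nabla w .
\end{equation}
In this subsection and the next, $A$ can be any random matrix satisfying \eqref{eq:ell}, on any standard probability space with a measurable and ergodic action of $\R\times\Z^d$ which preserves the measure. In particular, the results apply to the constant matrix $\bar A$. We put a bar on the corresponding objects.

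The generator of \eqref{eq:lin} is bounded and of finite range. Its propagator $U(t,s)$ therefore acts on $\ell^\infty$ and on exponentially weighted $\ell^2$ spaces. We set $U_s=U(0,-s)$ and denote by $\Gamma_s(x,y)$ its kernel, which is an $n\times n$ matrix. Note that $U(s,0)=U_s\circ\tau_{s,0}$.

We call a random operator $H$ \emph{covariant} if its kernel satisfies $H(x,y)\circ\tau_{0,z}=H(x+z,y+z)$. For such an operator we define
\[
\tn{H}^2=\E\sum_x|H(x,0)|^2=\E\sum_y|H(0,y)|^2 .
\]
This is the Hilbert--Schmidt norm per site. It is unchanged by taking adjoints and by time shifts.

The next inequality is obtained by the Fourier splitting of \citet{Nash}. Nash controls the low frequencies with an $L^1$ bound, which we do not have. We use an operator norm instead, as in the trace estimates of \citet{CFT}.

\begin{lemma}\label{lem:nash}
Let $H$ be a covariant operator on $\ell^2(\Z^d;\R^n)$ whose norm is almost surely at most $2$. Then, for every $\delta>0$,
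\begin{equation}\label{eq:nash}
\tn{H}^2\leq C\delta^d+C\delta^{-2}\tn{\nabla H}^2 .
\end{equation}
Consequently, $\tn{H}^{2+4/d}\leq C\tn{\nabla H}^2$.
\end{lemma}

\begin{proof}
Let $\hat H(k)=\sum_xe^{-ik\cdot x}H(x,0)$. For a deterministic complex $f$ with finite support, covariance and Parseval's identity give
\[
\E\|H^*f\|^2=\E\sum_y\Big|\sum_xH(x-y,0)^Tf(x)\Big|^2=\int_{\mathbb T^d}\E|\hat H(k)^*\hat f(k)|^2dk .
\]
This is at most $4\int|\hat f|^2$ for every $f$. Hence $\E[\hat H(k)\hat H(k)^*]\leq4I$ and $\E|\hat H(k)|^2\leq4n$ for almost every $k$. Now $\tn{H}^2=\int\E|\hat H|^2$ and $\tn{\nabla H}^2=\int|q|^2\E|\hat H|^2$. Splitting the first integral at $|k|=\delta$ proves \eqref{eq:nash}. The last claim follows by optimizing in $\delta$.
\end{proof}

We write $I_1=[0,2]$ and $I_t=[t,2t]$ for $t>1$, so that the intervals $I_{2^j}$, $j\geq0$, cover the half line.

\begin{proposition}\label{prop:bounds}
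Let $c=d^{-1/2}$. For every $t\geq1$,
\begin{align}
\E\sum_ye^{c|y|/\sqrt t}\,|\Gamma_s(0,y)|^2&\leq C(1+s)^{-d/2}\qquad(0\leq s\leq2t),\label{eq:b0}\\
\int_{I_t}\E\sum_ye^{c|y|/\sqrt t}\,|\nabla_x\Gamma_s(0,y)|^2\,ds&\leq Ct^{-d/2},\label{eq:b1}\\
\int_t^\infty\tn{\nabla U_s\nabla^*}^2\,ds&\leq Ct^{-1-d/2}.\label{eq:b2}
\end{align}
\end{proposition}

\begin{proof}
We use the exponential weights of \citet{Davies}. Let $|\theta|\leq1$, let $w$ solve \eqref{eq:lin}, and set $\tilde w=e^{\theta\cdot x}w$. We have
\begin{equation}\label{eq:twist}
e^{\theta\cdot x}\nabla w=\nabla\tilde w+y_-,\qquad e^{-\theta\cdot x}\nabla(e^{2\theta\cdot x}w)=\nabla\tilde w+y_+,
\end{equation}
where $y_\pm(x)$ has columns $(e^{\pm\theta_j}-1)\tilde w(x+e_j)$. Since $\|y_\pm\|\leq2|\theta|\|\tilde w\|$, there is $C_0$ such that
\[
\frac d{dt}\|\tilde w\|^2=-2\langle\nabla\tilde w+y_+,A_t(\nabla\tilde w+y_-)\rangle\leq-\lambda\|\nabla\tilde w\|^2+2C_0|\theta|^2\|\tilde w\|^2 .
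\]
Let $V_s$ be the covariant operator with kernel $e^{-C_0|\theta|^2s}e^{\theta\cdot(x-y)}\Gamma_s(x,y)$. The last inequality shows that $V_s$ is a contraction. We also apply it to the solutions started at time $0$ from $b\delta_0$, and sum over an orthonormal basis of vectors $b$. By stationarity in time and lemma \ref{lem:nash},
\[
\frac d{ds}\tn{V_s}^2\leq-\lambda\tn{\nabla V_s}^2\leq-C^{-1}\tn{V_s}^{2+4/d} .
\]
Since $\tn{V_0}^2=n$, we deduce that
\[
\tn{V_s}^2+\int_s^\infty\tn{\nabla V_u}^2du\leq C(1+s)^{-d/2} .
\]
We now take $\theta=\pm e_j/(2\sqrt t)$. The sum of the $2d$ weights $e^{-2\theta\cdot y}$ is at least $e^{c|y|/\sqrt t}$. This proves \eqref{eq:b0}. The first identity of \eqref{eq:twist} then gives \eqref{eq:b1}, because $\int_{I_t}|\theta|^2\tn{V_s}^2ds\leq Ct^{-d/2}$.

It remains to prove \eqref{eq:b2}. The function $s\mapsto U_s^*f$ solves \eqref{eq:lin} with coefficients $A_{-s}^T$. We use the energy inequality for this equation with data $b\delta_0$, and for \eqref{eq:lin} with data $\nabla^*(\zeta\delta_0)$. This gives
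\[
\frac d{ds}\tn{U_s}^2\leq-2\lambda\tn{U_s\nabla^*}^2,\qquad \frac d{ds}\tn{U_s\nabla^*}^2\leq-2\lambda\tn{\nabla U_s\nabla^*}^2 .
\]
By the second inequality, $\tn{U_s\nabla^*}$ is nonincreasing. The first one then yields $\lambda t\tn{U_t\nabla^*}^2\leq\tn{U_{t/2}}^2\leq Ct^{-d/2}$. Integrating the second one over $[t,\infty)$ ends the proof.
\end{proof}

These are the rates of the constant coefficient heat equation. Only stationarity was used to obtain them.

\subsection{A local limit theorem for the linearized dynamics}

We view $\nabla_x\Gamma_s(x,y)$ as a linear map from $\R^n$ to $M$. The kernel of $\bar U_s$ is written $\bar\Gamma_s(x-y)$. Its Fourier transform is $e^{-sL(q(k))}$, where
\begin{equation}\label{eq:L}
L(q)b=\big(\bar A(b\otimes q)\big)\,\overline q,\qquad q\in\mathbb C^d,\ b\in\mathbb C^n .
\end{equation}
Note that $\operatorname{Re}\langle L(q)b,b\rangle\geq\lambda|q|^2|b|^2$.

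\begin{theorem}\label{thm:llt}
As $t\to\infty$,
\[
\int_t^\infty\E\sum_y\big|\nabla_x\Gamma_s(0,y)-m\,\nabla\bar\Gamma_s(-y)\big|^2ds=o(t^{-d/2}).
\]
\end{theorem}

\begin{remark}
The gradient of the kernel does not become deterministic. The theorem says that, at leading order, all of its randomness is carried by the factor $m$.
\end{remark}

\begin{proof}
The low frequencies are handled by the resolvent method of \citet{PV} and \citet{CN}, and the high frequencies by \eqref{eq:b2}. Fix a unit vector $b\in\R^n$ and set
\[
X_s^k=\sum_ye^{ik\cdot y}\,\nabla_x\Gamma_s(0,y)b,\qquad \bar X_s^k=\big(e^{-sL(q(k))}b\big)\otimes q(k).
\]
By \eqref{eq:b0} and the Cauchy--Schwarz inequality, $\|X_s^k\|_2$ is bounded. We first show that
\begin{equation}\label{eq:J}
J(k):=\int_0^\infty e^{-2|k|^2s}\,\|X_s^k-m\bar X_s^k\|_2^2\,ds\longrightarrow0\qquad\text{as }k\to0 .
\end{equation}

Let $w$ solve \eqref{eq:lin} with $w_{-s}(y)=e^{ik\cdot y}b$. Then $\nabla w_{-u}(x)=e^{ik\cdot x}X^k_{s-u}\circ\tau_{-u,x}$ for $0\leq u\leq s$. We write \eqref{eq:lin} as $\partial_tw=\kappa\Delta w+\nabla^*(\kappa-A_t)\nabla w$ and use Duhamel's formula. It gives
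\[
X_s^k=e^{-\kappa s|q(k)|^2}b\otimes q(k)+\int_0^s\mathcal K_u(\kappa-A)X^k_{s-u}\,du,
\]
where $\mathcal K_u$ is the spectral multiplier $\zeta\mapsto e^{-u(i\omega+\kappa|q(k+p)|^2)}(\zeta\,\overline{q(k+p)})\otimes q(k+p)$. We take the Laplace transform in $s$ at the point $z=|k|^2\beta$, with $\beta=1+i\nu$ and $\nu\in\R$. The rescaled transform $Y_k=|k|\int_0^\infty e^{-zs}X_s^k\,ds$ solves
\begin{equation}\label{eq:Y}
Y_k=\frac{|k|\,b\otimes q(k)}{z+\kappa|q(k)|^2}+\cR_k(\kappa-A)Y_k,\qquad \cR_k=\int r(z+i\omega,k+p)\,d\Pi(\omega,p).
\end{equation}
The norm of $\cR_k$ is at most $1/\kappa$. By \eqref{eq:contr}, this equation is a contraction of ratio $\rho$, and $\|Y_k\|_2\leq C/|\beta|$. The rescaled transform $\bar Y_k$ of $\bar X^k$ obeys the same bound, since it corresponds to the coefficient $\bar A$.

Let $k\to0$ along a sequence such that $k/|k|\to e$, with $\nu$ fixed. If $(\omega,p)\neq(0,0)$, then $r(z+i\omega,k+p)\to r(i\omega,p)$. At $(0,0)$, the multiplier tends to $\zeta\mapsto(\zeta e)\otimes e/(\beta+\kappa)$. Hence $\cR_k$ converges strongly to the operator
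\[
f\mapsto\cR f+\frac{(\E[f]\,e)\otimes e}{\beta+\kappa} .
\]
The contractions being uniform, $Y_k$ converges in $L^2$ to the solution $Y$ of
\[
Y=b'\otimes e+\cR(\kappa-A)Y,\qquad b'=\frac{ib+\E[(\kappa-A)Y]\,e}{\beta+\kappa} .
\]
By \eqref{eq:m}, the first relation means that $Y=m(b'\otimes e)$. Since $\E\,m=I$ and $\E[Am]=\bar A$, the second one becomes $(\beta+L(e))b'=ib$. On the other hand,
\[
\bar Y_k=|k|\,\big((z+L(q(k)))^{-1}b\big)\otimes q(k)\longrightarrow b'\otimes e .
\]
So $\|Y_k-m\bar Y_k\|_2\to0$ for each $\nu$, and this quantity is at most $C/|1+i\nu|$. By Plancherel's theorem in time, $2\pi J(k)=\int_\R\|Y_k-m\bar Y_k\|_2^2\,d\nu$. Dominated convergence and the compactness of the unit sphere prove \eqref{eq:J}.

By Parseval's identity, the part of the integral of the theorem which lies in $[t,2t]$ is the sum, over an orthonormal basis of vectors $b$, of
\[
\int_{\mathbb T^d}\int_t^{2t}\|X_s^k-m\bar X_s^k\|_2^2\,ds\,dk .
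\]
Fix $R>0$. The frequencies $|k|\leq R/\sqrt t$ contribute at most
\[
Ce^{4R^2}R^d\,t^{-d/2}\sup_{0<|k|\leq R/\sqrt t}J(k)=o(t^{-d/2}).
\]
For the other frequencies we have $1\leq CR^{-2}t|q(k)|^2$. They contribute at most
\[
CR^{-2}t\int_t^{2t}\big(\tn{\nabla U_s\nabla^*}^2+\tn{\nabla\bar U_s\nabla^*}^2\big)ds\leq CR^{-2}t^{-d/2},
\]
by \eqref{eq:b2}. As $R$ is arbitrary, the integral over $[t,2t]$ is $o(t^{-d/2})$. We conclude by summing over the intervals $[2^jt,2^{j+1}t]$.
\end{proof}

\section{Large scale fluctuations of the interface}\label{sec:fluct}

From now on we fix $\xi$, we let $\eta$ be the solution given by theorem \ref{thm:steady}, and we take $A=Da(\eta_0(0))$. Thus $\bar A=D\bar a(\xi)$. We denote by $\bar\eta$ the solution given by the same theorem for the linear flux $p\mapsto\bar Ap$, with the same slope and the same noise.

\subsection{A representation of the fluctuations}

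For a local observable $F$ and $s\geq0$, we define
\[
v_s^F=\E\big[U_s^*\nabla^*\partial F\,\big|\,\cF_{-s}\big],\qquad \bar v_s^F(y)=\nabla\bar\Gamma_s(-y)^T\,D\bar F(\xi).
\]
The second function is deterministic. It is what the first one becomes for the linear dynamics and the linear observable $\langle D\bar F(\xi),\bar\eta(0)\rangle$.

\begin{proposition}\label{prop:rep}
For every local observable $F$,
\begin{equation}\label{eq:CO}
F(\eta_0)-\bar F(\xi)=\int_{-\infty}^0\langle v^F_{-t},\sigma\,dB_t\rangle .
\end{equation}
Moreover,
\begin{align}
\int_{I_t}\E\sum_ye^{c|y|/\sqrt t}\big(|v_s^F(y)|^2+|\bar v_s^F(y)|^2\big)ds&\leq Ct^{-d/2}\qquad(t\geq1),\label{eq:vtail}\\
\int_t^\infty\E\|v_s^F-\bar v_s^F\|^2ds&=o(t^{-d/2})\qquad(t\to\infty).\label{eq:verr}
\end{align}
\end{proposition}

\begin{proof}
We use the following form of the Clark--Ocone formula. Let $G$ be a square integrable function of the noise on $[-T,0]$, which is Lipschitz under Cameron--Martin shifts. Suppose that its derivative under the shift $dB_t\mapsto dB_t+h_tdt$ is $\int\langle D_tG,h_t\rangle dt$. Then $G$ has Malliavin derivative $DG$ \citep{ES}, and $G=\E G+\int\langle\E[D_tG|\cF_t],dB_t\rangle$ \citep[Proposition 1.3.14]{Nualart}. Malliavin calculus was applied to reversible lattice dynamics by \citet{CF}.

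Fix $T$ and condition on $\cF_{-T}$. Shifting the noise by $\epsilon h$, with $h\in L^2([-T,0];\ell^2)$, changes the interface by $\epsilon w$. Here $w_{-T}=0$ and
\[
\partial_tw=-\nabla^*A'_t\nabla w+\sigma h_t,\qquad A_t'=\int_0^1Da(\eta_t+u\epsilon\nabla w_t)\,du .
\]
The energy inequality gives $\|w_t\|\leq|\sigma|\int\|h_u\|du$, which is the Lipschitz property. It also shows that $A'\to A$ pointwise as $\epsilon\to0$. As $A'$ is bounded, Gronwall's lemma gives $w_0\to\int_{-T}^0U(0,t)\sigma h_t\,dt$ in $\ell^2$. So $D_tF=\sigma^TU_{-t}^*\nabla^*\partial F$, and
\[
F(\eta_0)-\E[F(\eta_0)|\cF_{-T}]=\int_{-T}^0\langle v^F_{-t},\sigma\,dB_t\rangle .
\]
The $\sigma$-field $\bigcap_T\cF_{-T}$ is trivial by Kolmogorov's zero-one law. Letting $T\to\infty$ proves \eqref{eq:CO}.

Next, we have the finite sum
\[
v_s^F(y)=\sum_z\E\big[\nabla_x\Gamma_s(z,y)^T\partial F(z)\,\big|\,\cF_{-s}\big].
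\]
Since $\partial F$ is bounded, \eqref{eq:vtail} follows from \eqref{eq:b1} and Jensen's inequality.

To prove \eqref{eq:verr}, we make two replacements in this sum. By theorem \ref{thm:llt}, shifted by $z$, we may replace $\nabla_x\Gamma_s(z,y)$ by $m_0(z)\nabla\bar\Gamma_s(z-y)$. By \eqref{eq:b2} for $\bar A$, we may then replace $\nabla\bar\Gamma_s(z-y)$ by $\nabla\bar\Gamma_s(-y)$. Each step costs $o(t^{-d/2})$ in \eqref{eq:verr}. We are left with
\[
\nabla\bar\Gamma_s(-y)^T\,\E[\Theta|\cF_{-s}],\qquad\Theta=\sum_zm_0(z)^T\partial F(z)\in L^2 .
\]
As $s\to\infty$, $\E[\Theta|\cF_{-s}]$ converges in $L^2$ to $\E\Theta$, which is $D\bar F(\xi)$ by \eqref{eq:DF}. Since $\int_t^\infty\|\nabla\bar\Gamma_s\|^2ds\leq Ct^{-d/2}$, the proof is complete.
\end{proof}

Let us record two consequences. First, consider the operator
\[
\cE_s=\E[U_s|\cF_{-s}]-\bar U_s .
\]
It is covariant and its norm is at most $2$. The observables $\langle\zeta,\eta(0)\rangle$ have $D\bar F=\zeta$, so \eqref{eq:verr} gives
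\begin{equation}\label{eq:eps}
\varepsilon(t):=\int_t^\infty\tn{\nabla\cE_s}^2ds=o(t^{-d/2}).
\end{equation}
Let $g:\Z^d\to M$ be deterministic with finite support. We apply \eqref{eq:CO} to both dynamics, and use Minkowski's inequality for $s\geq t$. We find that, for every $t>0$,
\begin{equation}\label{eq:compare}
\E\langle g,\eta_0-\bar\eta_0\rangle^2\leq C\int_0^t\E\|\cE_s^*\nabla^*g\|^2ds+C\|g\|_{\ell^1}^2\,\varepsilon(t).
\end{equation}

Second, \eqref{eq:CO} shows that $\bar\eta$ is Gaussian. It is the gradient of a height field with spectral density $S(q(k))$, where
\begin{equation}\label{eq:S}
S(q)=\int_0^\infty e^{-sL(q)}\,\Sigma\,e^{-sL(q)^*}ds .
\end{equation}
At time lag $t\geq0$ the density is $e^{-tL(q(k))}S(q(k))$. The function $S$ is smooth on $\mathbb C^d\setminus\{0\}$, and $S(\alpha q)=|\alpha|^{-2}S(q)$ for every complex $\alpha\neq0$.

\subsection{The Edwards--Wilkinson limit}

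For $g\in C_c^\infty(\R^d;M)$ we set
\[
\Xi_N(t,g)=N^{-d/2}\sum_x\big\langle g(x/N),\eta_{N^2t}(x)-\xi\big\rangle,
\]
and we define $\bar\Xi_N$ from $\bar\eta$ in the same way. The candidate limit is the gradient of the stationary solution of
\begin{equation}\label{eq:EW}
\partial_t\Phi=\operatorname{div}\big(D\bar a(\xi)\nabla\Phi\big)+\sigma\dot W\qquad\text{in }\R\times\R^d,
\end{equation}
where $\dot W$ is a space-time white noise. This gradient is the centered Gaussian process $\Xi$, stationary in time, such that for $t\geq0$
\begin{equation}\label{eq:limcov}
\E[\Xi(t,g)\,\Xi(0,g')]=\int_{\R^d}\big(\hat g(k)k\big)^*e^{-tL(k)}S(k)\big(\hat g'(k)k\big)\frac{dk}{(2\pi)^d}.
\end{equation}

\begin{theorem}\label{thm:EW}
For all $t$ and $g$, we have $\E|\Xi_N(t,g)-\bar\Xi_N(t,g)|^2\to0$ as $N\to\infty$. The finite dimensional distributions of $\Xi_N$, and their covariances, converge to those of $\Xi$.
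\end{theorem}

\begin{remark}
If $n=1$, then $S(k)=\sigma^2/(2\langle\bar Ak,k\rangle)$. The steady state then scales to the Gaussian free field whose stiffness is proportional to the symmetric part of $D\bar a(\xi)$.
\end{remark}

\begin{proof}
By stationarity we may take $t=0$. The function $g_N=N^{-d/2}g(\cdot/N)$ satisfies $\|\nabla^*g_N\|\leq C/N$ and $\|g_N\|_{\ell^1}\leq CN^{d/2}$. We use \eqref{eq:compare} with the cutoff time $\delta N^2$, where $\delta>0$. It gives
\[
\E|\Xi_N(0,g)-\bar\Xi_N(0,g)|^2\leq C\delta+CN^d\varepsilon(\delta N^2).
\]
The last term tends to $0$ by \eqref{eq:eps}, and $\delta$ is arbitrary. This proves the first claim.

The process $\bar\Xi_N$ is Gaussian. Its covariance is given by \eqref{eq:limcov}, with the integral restricted to $N\mathbb T^d$, with $k$ replaced by $Nq(k/N)$ or its conjugate, and with $\hat g,\hat g'$ replaced by their Riemann sums. We have $Nq(k/N)\to ik$. The Riemann sums converge, and they are bounded by $C(1+|k|)^{-d}$ on $N\mathbb T^d$. Since $|q|^2S(q)$ is bounded, dominated convergence ends the proof.
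\end{proof}

\subsection{Correlations of local observables}

Theorem \ref{thm:EW} describes averages over large regions. We now look at two single observables far from each other. We write $G_x$ for the translate $\eta\mapsto G(\eta(x+\cdot))$.

\begin{theorem}\label{thm:cov}
Let $F$ and $G$ be local observables. As $|x|\to\infty$,
\[
\Cov_{\mu_\xi}(F,G_x)=K(x)+o(|x|^{-d}),
\]
where $K$ is smooth and homogeneous of degree $-d$ on $\R^d\setminus\{0\}$. It is the restriction to this set of the inverse Fourier transform of
\[
k\longmapsto\big\langle D\bar G(\xi)k,\;S(k)\,D\bar F(\xi)k\big\rangle .
\]
\end{theorem}

\begin{remark}
The kernel $K$ vanishes identically only if this function of $k$ is constant. For $n=1$, $\sigma\neq0$ and $F=G=\nabla_1\phi(0)$, the function is $\sigma^2k_1^2/(2\langle\bar Ak,k\rangle)$. The decay rate $|x|^{-d}$ is therefore attained.
\end{remark}

\begin{proof}
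By \eqref{eq:CO} and It\^o's isometry,
\[
\Cov_{\mu_\xi}(F,G_x)=\int_0^\infty\E\sum_y\big\langle v_s^F(y),\Sigma\,v_s^G(y-x)\circ\tau_{0,x}\big\rangle\,ds .
\]
Let $\bar C(x)$ be the same expression with $\bar v$ in place of $v$. Fix $\delta>0$. For large $|x|$, let $t\geq2$ be the power of $2$ which lies in $[\delta|x|^2,2\delta|x|^2)$.

On $[t,\infty)$, the two integrals differ by $o(t^{-d/2})=o(|x|^{-d})$. This follows from \eqref{eq:verr}, \eqref{eq:vtail} and the Cauchy--Schwarz inequality.

The interval $[0,t]$ is the union of the $I_u$, where $u$ runs over the powers of $2$ with $1\leq u<t$. Since $|y|+|y-x|\geq|x|$, the bound \eqref{eq:vtail} and the Cauchy--Schwarz inequality show that $I_u$ contributes at most
\[
Cu^{-d/2}e^{-c|x|/(2\sqrt u)}\leq Cu\,|x|^{-d-2}
\]
to each integral. The sum over $u$ is at most $C\delta|x|^{-d}$. As $\delta$ is arbitrary, we have proved that $\Cov_{\mu_\xi}(F,G_x)=\bar C(x)+o(|x|^{-d})$.

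It remains to expand $\bar C$. By Parseval's identity,
\[
\bar C(x)=\int_{\mathbb T^d}e^{ik\cdot x}h(q(k))\,dk,\qquad h(q)=(D\bar G(\xi)q)^TS(q)\,D\bar F(\xi)\overline q .
\]
The function $h$ is smooth away from $0$ and invariant under multiplication of $q$ by a nonzero complex number. Since $q(k)=ik+O(|k|^2)$, the derivatives of order $\ell$ of $h(q(k))-h(k)$ are $O(|k|^{1-\ell})$ near $0$. Let $\chi$ be a smooth cutoff with small support, equal to $1$ near $0$. We write
\[
h(q(k))=(1-\chi)\,h(q(k))+\chi\,\big(h(q(k))-h(k)\big)+\chi\,h(k).
\]
The first term is smooth on the torus, so its transform decays faster than any power. For the second term, integration by parts on the shell $|k|\sim2^{-j}$ gives the bound $C2^{-j(d+1)}(1+2^{-j}|x|)^{-d-2}$. The sum over $j$ is $O(|x|^{-d-1})$. The transform of the third term is $K(x)$, up to a rapidly decreasing function. Hence $\bar C(x)=K(x)+O(|x|^{-d-1})$.
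\end{proof}

At long distance, an observable thus matters only through the derivative of its mean with respect to the slope.

\subsection{Height differences}

The gradient field determines the centered height difference
\[
\psi(x)=\phi_0(x)-\phi_0(0)-\xi x\in\R^n .
\]

\begin{theorem}\label{thm:2d}
If $d\geq3$, then $\sup_x\E|\psi(x)|^2<\infty$. If $d=2$, then as $|x|\to\infty$
\[
\frac{\E[\psi(x)\psi(x)^T]}{\log|x|}\longrightarrow Q:=\frac1{2\pi^2}\int_0^{2\pi}S(\cos\alpha,\sin\alpha)\,d\alpha,
\]
and $\psi(x)/\sqrt{\log|x|}$ converges in law to the centered Gaussian vector with covariance $Q$. The matrix $Q$ is positive definite if $\sigma$ is invertible.
\end{theorem}

\begin{proof}
Let $b$ be a unit vector. Summing along a shortest lattice path, we write $\langle b,\psi(x)\rangle=\langle g,\eta_0-\xi\rangle$, with $\nabla^*g=b(\delta_x-\delta_0)$ and $\|g\|_{\ell^1}\leq C|x|$. By \eqref{eq:CO}, the variance of this quantity is at most $C\int_0^\infty\tn{U_s}^2ds$. The integral is finite for $d\geq3$, by \eqref{eq:b0}.

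Let $d=2$. We apply lemma \ref{lem:nash} to $\cE_s$ with $\delta=\gamma/\sqrt t$, where $\gamma>0$. This gives
\[
\int_t^{2t}\tn{\cE_s}^2ds\leq C\gamma^2+C\gamma^{-2}t\,\varepsilon(t).
\]
By \eqref{eq:eps}, and since $\gamma$ is arbitrary, the left-hand side tends to $0$ as $t\to\infty$. Summing over dyadic intervals, we get $\int_0^t\tn{\cE_s}^2ds=o(\log t)$. Let $\bar\psi$ be the centered height difference of $\bar\eta$. Then \eqref{eq:compare}, with $t=|x|^2$, yields
\[
\E|\psi(x)-\bar\psi(x)|^2\leq C\int_0^{|x|^2}\tn{\cE_s}^2ds+C|x|^2\varepsilon(|x|^2)=o(\log|x|).
\]
It is therefore enough to study the Gaussian vector $\bar\psi(x)$. Its covariance is
\[
\int_{\mathbb T^2}2(1-\cos k\cdot x)\,S(q(k))\,dk .
\]
We have $S(q(k))=S(k)+O(|k|^{-1})$, and $\int_0^1(1-\cos us)\,ds/s=\log^+|u|+O(1)$. In polar coordinates, the covariance is thus $Q\log|x|+O(1)$. The last claim follows from \eqref{eq:S}.
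\end{proof}

\section{Comment on the method and comparison with the reversible case}\label{sec:comment}

In the reversible case, the Helffer--Sj\"ostrand formula expresses a covariance through one heat kernel, averaged under the Gibbs measure. This is the starting point of \citet{NS} and \citet{GOS}. Without reversibility, formula \eqref{eq:CO} gives instead a product of two conditioned kernels. Convergence of the mean kernel is then not sufficient. This is why theorem \ref{thm:llt} is stated in mean square and keeps track of the random factor $m$.

The identity $\bar A=D\bar a(\xi)$ is the analogue of the fluctuation-dissipation relation of \citet{AW} and \citet{AD}. It survives although there is no surface tension. Its proof is short in our setting, because \eqref{eq:m} is the derivative of \eqref{eq:fix}.

One may ask whether reversibility is restored at large scales. Equation \eqref{eq:EW} is reversible exactly when $L(k)S(k)$ is symmetric for all $k$. By the relation $LS+SL^T=\Sigma$, this is the case exactly when $L(k)\Sigma$ is symmetric for all $k$. We find two situations.
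\begin{itemize}
\item If $n=1$, the limit is always reversible, whatever the microscopic dynamics.
\item If $n\geq2$, it need not be. Take $\sigma=I$ and $a(p)=p+Kp+\epsilon f(p)$. Here $K$ is a nonzero antisymmetric $n\times n$ matrix and $f$ is $C^1$ with a bounded derivative. Then $\bar A=I+K+\epsilon\E[Df(\eta_0(0))m]$. So $L(k)=|k|^2(I+K+O(\epsilon))$, which is not symmetric for small $\epsilon$.
\end{itemize}

\section{Conclusion}\label{sec:concl}

We have shown that the Gaussian description of convex gradient interfaces does not depend on detailed balance. For every flux satisfying \eqref{eq:ell}, and every slope, the steady state is unique. Its scaling limit, the leading term of its correlations and, in two dimensions, the law of its large height differences are those of one linear equation. That equation is determined by the noise and by the derivative of the effective flux.

Some questions are left open. We give no rate of convergence, and theorem \ref{thm:EW} concerns finite dimensional distributions. We do not treat fluxes with an unbounded derivative, noise which depends on the interface, or the continuum equation of \citet{CDS}.

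\end{document}
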